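\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\P{\mathbb{P}}
\def\V{\mathcal{V}}\def\cH{\mathcal{H}}\def\cO{\mathcal{O}}\def\N{\mathsf{N}}\def\fS{\mathfrak{S}}
\def\l{\lambda}\def\e{\varepsilon}\def\vp{\varphi}\def\ol{\overline}\def\ot{\otimes}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\PSL{\mathrm{PSL}}\def\dR{\mathrm{dR}}
\def\End{\operatorname{End}}\def\Ind{\operatorname{Ind}}\def\Sym{\operatorname{Sym}}\def\ad{\operatorname{ad}}

\begin{document}

\title{On the automorphy of hypergeometric motives of rank three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motives of the hypergeometric functions ${}_{d+1}F_d(a_0,\dots,a_d;1,\dots,1;\l)$, for $d=2,3,4$ and arbitrary non-integral rational $a_i$, are automorphic for all but finitely many $\l$ in any given totally real field. In particular, all but finitely many rational fibers of the mirror quintic family, and of the other thirteen hypergeometric families of Calabi--Yau threefolds, are modular. The proof links these motives, by a chain of congruences, to a symmetric power of an elliptic curve.
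\end{abstract}

\maketitle

\section{Introduction}

The functions ${}_{d+1}F_d(a_0,\dots,a_d;1,\dots,1;\l)$ with rational $a_i$ are periods of motives of rank $d+1$, which are expected to be automorphic. In this paper we prove this for $d=2,3,4$, for all parameters, and for all but finitely many $\l$ in a totally real field.

These motives appear in the last section of Asakura--Otsubo \cite{ao}. Let $N\ge3$ and $a=(a_0,\dots,a_d)$ with $0\ne a_i\in N^{-1}\Z/\Z$. The group $\mu_N^{d+1}$ acts on the hypersurface
\[U_{N,\l}^{(d)}:\ \prod_{i=0}^d(1-x_i^N)=\l .\]
Let $V_{a,\l}$ be the eigenspace of $H^d_c(U_{N,\l}^{(d)},\ol\Q_p)$ for the character $(\zeta_i)\mapsto\prod\zeta_i^{Na_i}$. Its Frobenius traces are hypergeometric functions over finite fields. Our main result (Theorem \ref{main}) is that, \emph{if $k$ is totally real and $d\in\{2,3,4\}$, then for all but finitely many $\l\in k$, $V_{a,\l}$ comes from a cuspidal automorphic representation of $\GL_{d+1}$ over $k(\mu_N)$.} The case $d=3$ contains the fourteen hypergeometric families of Calabi--Yau threefolds \cite{dm}, such as the mirror quintic, where $a=(\frac15,\frac25,\frac35,\frac45)$. For these we obtain automorphy over $k$ itself, and hence entire $L$-functions (Corollary \ref{cy}).

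Potential automorphy, which gives only meromorphic continuation, is known by Harris--Shepherd-Barron--Taylor \cite{hst} and Patrikis--Taylor \cite{pt}. For $d=3$, automorphy is known for special fibers, such as those at $\l=1$ \cite{ltyz}, and Tsuzuki--Yamauchi \cite{ty} studied it modulo $2$ for the quintic.

The adelic function of \cite{ao} interpolates all parameters integrally. Accordingly, parameters which differ by $p$-power torsion give congruent representations modulo $p$. Darmon \cite{darmon} proposed to transport modularity along such congruences in rank two. Mocanu--Pacetti--Villagra Torcomian \cite{mpv} recently did so under a $2$-adic condition on the parameters. They keep the residual image large by inserting an auxiliary prime in the parameters, after Khare--Wintenberger \cite{kw}. We use both ideas.

In higher rank, the hypergeometric family has no evident automorphic member from which to start. Our main observation, in Section \ref{s2}, is that a quadratic transformation makes it meet a second rigid family, Simpson's even or odd family \cite{simpson}. In ranks $n\le5$, the second family contains $\Sym^{n-1}$ of an elliptic curve, here the curve with
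\[j=-432\,(1-\l)^2/\l .\]
The residual images along the resulting chain are controlled by Faltings' theorem, in the manner of \cite{fls}.

The chain passes through congruences at wildly ramified primes, and for $n=4,5$ the prime $2$ is among them. In Section \ref{s3} we study the local representations. We show that rigidity forces their monodromy operators to be zero or regular. We also need potential diagonalizability in the sense of \cite{blggt}, beyond the ordinary, Fontaine--Laffaille and Barsotti--Tate cases and the three-dimensional case of Bartlett--Le Hung--Levin \cite{bll}, so we include a proof. In Section \ref{s4} we deduce a lifting theorem valid at every prime from a theorem of Thorne \cite{thorne}. The method is Harris' tensor product trick as developed in \cite{blggt}; see \cite{dieu} for another recent variant. Section \ref{s5} proves the main theorem. Section \ref{s6} treats Calabi--Yau threefolds and the limits of the method. In particular, the finite exceptional set is not effective.

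\subsection*{Notations}
Put $L=\P^1-\{0,1,\infty\}$, with coordinate $x$ and inclusion $j\colon L\to\P^1$. Except in Section \ref{s3.3}, $n=d+1\in\{3,4,5\}$. The field $k$ is totally real. We fix isomorphisms $\ol\Q_p\simeq\C$ and write $\e$ for the cyclotomic character. A bar over a representation denotes reduction modulo $p$. A unipotent or nilpotent operator is \emph{regular} if it has one Jordan block.

Let $F$ be an imaginary CM field and $\rho\colon G_F\to\GL_n(\ol\Q_p)$. We call $\rho$ \emph{regular} if it is unramified almost everywhere and de Rham with distinct Hodge--Tate weights. It is \emph{polarized} if, for each complex conjugation $c$, it has a perfect symmetric pairing with
\[\langle\rho(g)u,\rho(cgc)v\rangle=\e(g)^{1-n}\langle u,v\rangle .\]
It is \emph{automorphic} if it is attached to a regular algebraic cuspidal representation. Let $\N_v(\rho)$ be the monodromy operator of its Weil--Deligne representation at $v$.

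For polarized automorphic representations we freely use local-global compatibility and purity at all finite places \cite{car}, and solvable base change and descent \cite[Lemma 2.2.2]{blggt}. A \emph{base change} is a solvable CM extension linearly disjoint from the fields cut out by the residual representations at hand. Its completions can be prescribed at finitely many places \cite[Lemma 4.1.2]{cht}.

\section{Two families of rigid local systems}\label{s2}

\subsection{Definition}
A local system of rank $n$ on $L(\C)$ is a triple of matrices with $T_0T_1T_\infty=1$. Over any coefficient field,
\begin{equation}\label{ep}
\chi\bigl(\P^1,j_*\mathcal{H}om(\V,\V')\bigr)=\sum_{s=0,1,\infty}\dim\operatorname{Hom}_{T_s}(\V,\V')-n^2 .
\end{equation}
If this number is positive and $\V$ is irreducible, then $\V\simeq\V'$. For $\V=\V'$ irreducible it is at most $2$. Equality means that $H^1(\P^1,j_*\mathcal{E}nd\,\V)=0$, and $\V$ is then called \emph{rigid}. We consider two types of systems. In both, $T_0$ is regular unipotent and all eigenvalues are roots of unity.

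\emph{Type H.} For $\theta=(b_1,\dots,b_n)$ with $b_i\ne1$, let $\cH_\theta$ be the system in which $T_0$ and $T_\infty^{-1}$ are the companion matrices of $(X-1)^n$ and $\prod(X-b_i^{-1})$. Then $T_1$ is a pseudo-reflection with eigenvalues $c_1=1$ and $c_2=\prod b_i^{-1}$. By Levelt's theorem \cite[\S3]{bh}, $\cH_\theta$ is irreducible and rigid, and it is the only irreducible system with these eigenvalues in which $T_1$ is a pseudo-reflection. It stays irreducible over any field in which all $b_i\ne1$.

\emph{Type S.} Here $\theta=(c_1,c_2;b_1,b_2,b_3)$. The matrices $T_1$ and $T_\infty$ are semisimple, with distinct eigenvalues $c_i$ and $b_i$ of the following multiplicities, and $\det T_1T_\infty=1$.
\[\begin{array}{c|ccc} n&3&4&5\\\hline T_1&(2,1)&(2,2)&(3,2)\\ T_\infty&(1,1,1)&(2,1,1)&(2,2,1)\end{array}\]
By \eqref{ep}, an irreducible system of this type is rigid and is determined by $\theta$.

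In each type the parameters are torsion points of a torus $\Theta$, and we write $\V_\theta$ for the system. Put $\kappa=b_2b_3/b_1^2$ in type S with $n=4$, and $\kappa=c_1/c_2$ otherwise. We call $\theta$ \emph{generic} if $c_1\ne c_2$, the $b_i$ are distinct, $\kappa\ne1$, and no product of $r$ eigenvalues of $T_1$ and $r$ eigenvalues of $T_\infty$ equals $1$ for $0<r<n$. This excludes finitely many proper algebraic subgroups of $\Theta$.

Let $E$ be an elliptic curve over $L_\Q$ with $j$-invariant $1728/x$ and multiplicative reduction at $0$. Its local monodromies at $1$ and $\infty$ have projective orders $2$ and $3$. Hence $\Sym^{n-1}H^1(E)$ is an irreducible system of type S. Call its parameter $\theta_E$.

\begin{lem}
An irreducible system $\V_\theta$ of type S exists for every generic $\theta$.
\end{lem}
\begin{proof}
We use \cite[Theorems 1.3, 1.5]{cb}. Since $\V_{\theta_E}$ is rigid, the dimension vector of its conjugacy classes is a root. So for every $\theta$ there is a triple in the closures of the prescribed classes. It is irreducible by genericity, as one sees by taking determinants on a subsystem. Then \eqref{ep} forces $T_0$ to be regular.
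\end{proof}

Fix a root of unity $b$ of order $7$. Let $\theta_W=(1,-1;b,-b,b_3)$ be of type S, so that $b_3=\pm b^{1-n}$, and let $\theta_W'=(b^2,\dots,b^2)$ be of type H. Put $z(x)=-4x/(1-x)^2$.

\begin{lem}\label{quad}
The parameter $\theta_W$ is generic, and $z^*\V_{\theta_W}$ is the tensor product of $\cH_{\theta_W'}$ with a system of rank one and finite order.
\end{lem}
\begin{proof}
The products in the definition of genericity are $\pm b^r$ and $\pm b^{r-n}$, so they differ from $1$. The other conditions are clear. The pull-back is semisimple and has regular unipotent monodromy at $0$ and $\infty$, so it is irreducible. At $x=-1$ the monodromy is $T_1^2=1$. At $x=1$ it is $T_\infty^2$, which is $b^2$ times a pseudo-reflection. Twist, and apply Levelt's theorem.
\end{proof}

\subsection{Galois representations}
Let $F$ be a CM field containing $k$ and the entries of $\theta$.

\begin{ppn}\label{gal}
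The system $\V=\V_\theta$ has a unique descent to a lisse $\ol\Q_p$-sheaf on $L_F$ for which $G_F$ acts trivially on the line $(j_*\V)_0$. For $\l\in L(k)$, its stalks $\rho_{\theta,\l}$ form, as $p$ varies, a pure weakly compatible system. They are polarized and have $n$ consecutive Hodge--Tate weights at each embedding.
\end{ppn}
\begin{proof}
Two descents differ by a character of $G_F$, whence the uniqueness. By Katz \cite[Theorems 5.5.4, 8.4.1]{rls}, there is a pure compatible system of descents, cut out from the cohomology of a family of smooth affine hypersurfaces. The associated variations of Hodge structure have regular unipotent monodromy at $0$. Their limit mixed Hodge structures show that the Hodge numbers are $1,\dots,1$. The characters on the lines $(j_*\V)_0$ are compatible \cite[Th\'eor\`eme 9.8]{deligne}, so they come from an algebraic Hecke character \cite{henniart}. Twist by its inverse.

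The complex conjugate of $\V$ has the same local monodromies as its dual, and $G_F$ acts on the coinvariants at $0$ by $\e^{1-n}$. Rigidity and uniqueness therefore give a pairing $B_I$ with multiplier $\e^{1-n}$ over each interval $I$ of $L(\R)$. If $s$ is an end of $I$, complex conjugation inverts the loop around $s$. So $T_s$ is self-adjoint for $B_I$, and the pairing on the other side of $s$ is $B_I(u,T_s^{\pm1}v)$ up to a scalar. A form for which a cyclic operator is self-adjoint is symmetric. Apply this to $T_0$; it follows that all three forms are symmetric.
\end{proof}

Any other descent with de Rham stalks differs from this one by an algebraic Hecke character, which does not affect automorphy. Putting $y_i=1-x_i^N$ exhibits $V_{a,\l}$ as the stalk of a multiplicative convolution of Kummer sheaves in $1-y_i$. By \cite[\S\S8.2, 8.4]{esde}, this convolution is a descent of $\cH_\theta$ with $b_i=\exp(\pm2\pi\sqrt{-1}\,a_{i-1})$. So it suffices to study $\rho_{\theta,\l}$.

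\begin{lem}\label{cong}
Let $\theta,\theta'$ be of the same type, with $\theta'/\theta$ of $p$-power order. Suppose that $\ol\V_\theta$ is irreducible. In type S, suppose also that the $c_i$, and likewise the $b_i$, are distinct modulo $p$. Then $\ol T_0$ is regular, and $\ol\V_\theta\simeq\ol\V_{\theta'}$ on $L_F$.
\end{lem}
\begin{proof}
In type H, the companion matrices are congruent. In type S, the number \eqref{ep} for the two reductions is at least $2$, and \eqref{ep} for $\ol\V_\theta$ itself shows that $\ol T_0$ is regular. So in both cases the reductions are geometrically isomorphic, and they differ by a character of $G_F$. It is trivial, because $\ker(\ol T_0-1)$ is the reduction of the invariant line.
\end{proof}

\subsection{Residual monodromy}
We shall reduce $\V_\theta$ modulo $p$ in two situations.
\begin{itemize}
\item[(A)] $\theta$ is fixed, and $p$ is sufficiently large.
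\item[(B)] $\theta=\theta_0\delta$, where $\theta_0^M=1$ and $p\mid M$, and $\delta$ is generic of sufficiently large prime order $\ell\equiv-1\pmod{8M}$.
\end{itemize}

\begin{lem}\label{mon}
In both cases, the projective monodromy group of $\ol\V_\theta$ is almost simple. Its socle $S$ is of Lie type in characteristic $p$ and acts irreducibly. In case (B), $S=\PSL_n(q)$ with $q^n>\ell$.
\end{lem}
\begin{proof}
The monodromy group $\Gamma$ is irreducible: in case (A) by spreading out, and in case (B) by the genericity of $\delta$. By Larsen--Pink \cite[Theorem 0.2]{lp}, it has normal subgroups $\Gamma_2\subset\Gamma_1$ with the following properties. The index $[\Gamma:\Gamma_1]$ is bounded in terms of $n$, the quotient $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $p$, and $\Gamma_2$ is abelian of order prime to $p$. (The normal $p$-subgroup in their theorem is trivial here.)

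In case (A), let $\mathcal T=\{\ol T_0\}$. In case (B), let $\mathcal T$ consist of the $\ell$-parts of $\ol T_1$ and $\ol T_\infty$; these have the same eigenspaces as $\ol T_1$ and $\ol T_\infty$. In either case $\mathcal T$ acts indecomposably. Its elements have large prime order, so they lie in $\Gamma_1$ and preserve each eigenspace of $\Gamma_2$. Hence $\Gamma_1$ is irreducible and $\Gamma_2$ is scalar. If $\Gamma_1/\Gamma_2$ is not simple, then $n=4$ and the representation is a tensor product of two planes. Such a group contains no regular unipotent element, which settles (A).

Consider (B). By Steinberg's theorems, as $n\le5$, either the projective representation of $\Gamma_1$ is the natural one of $\PSL_n(q)$, or it is self-dual, or it is the natural one of $\mathrm{PSU}_n(q)$. In the last two cases it is dual to its twist by some power $q'\ge1$ of $p$. Applied to $\mathcal T$, this gives $\kappa(\delta)^{q'}=\kappa(\delta)^{-1}$, so $q'\equiv-1\pmod\ell$. This is impossible, because $p$ is a square modulo $\ell$ and $-1$ is not. Finally, $\ell$ divides $|S|$.
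\end{proof}

\begin{ppn}\label{spec}
In both cases, for a fixed $F$ and all but finitely many $\l\in L(k)$, the projective image of $\ol\rho_{\theta,\l}(G_F)$ contains $S$. In case (B) it lies in $\PGL_n(q)$. If moreover $p=2$ and $n=4$, the reduced pairings are not alternating.
\end{ppn}
\begin{proof}
Let $G$ be the geometric projective monodromy group. If the image does not contain $S$, then $\l$ lifts to an $F$-point of one of finitely many covers of $L$. Each geometric component of such a cover is given by a transitive $G$-set on which $S$ acts non-trivially.

By Liebeck--Saxl \cite[Theorem 1]{ls}, in a faithful primitive action of an almost simple group of Lie type over $\F_q$, a non-trivial element fixes a proportion at most $\eta(q)$ of the points, where $\eta(q)\to0$ as $q\to\infty$. Passing to $S$-orbits and maximal blocks gives the same bound for our $G$-sets. The orders $e_s$ of $T_s$ in $G$ satisfy $\sum1/e_s\le41/42$, since $G$ is neither solvable nor $A_5$. So a component of degree $D$ and genus $g$ satisfies
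\[2g-2\ge D\bigl(1/42-3\eta(q)\bigr)>0 .\]
Faltings' theorem gives the first assertion. The second holds because $\PGL_n(q)$ is the normalizer of $S$.

Suppose that $\ol B_I$ is alternating. The eigenspaces of a self-adjoint semisimple operator are orthogonal, so they have even dimension. Since $\ol T_\infty$ has a simple eigenvalue, $\infty$ is not an end of $I$, and so $I=(0,1)$. But then $\ol B_I(u,\ol T_1^{\pm1}u)=0$ for all $u$, since $\ol T_1$ is semisimple. So the form on $(1,\infty)$ is alternating, which we have just excluded.
\end{proof}

\section{Local representations}\label{s3}

\subsection{The monodromy operator}
Let $K=F_v$ have residue characteristic $p'\ne p$, and suppose that $\ol\V=\ol\V_\theta$ is irreducible. Monodromy on an analytic open set $X\subset\P^1$ over $\C_{p'}$ refers to finite \'etale covers of $X\cap L$. Let $R\le1$ be the largest number such that the projective monodromy group of $\ol\V$ on $|x|<R$ is a $p$-group. It depends only on $\ol\V$.

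\begin{ppn}\label{dich}\
\begin{enumerate}
\item If $|\l|<R$, then $\N_v(\rho_{\theta,\l})$ is regular.
\item If $|\l|\ge R$ and $T_1$, $T_\infty$ have finite order, then $\N_v(\rho_{\theta,\l})=0$.
\end{enumerate}
\end{ppn}
\begin{proof}
Enlarge $K$, and take an equivariant semistable model of the Galois cover trivializing $\ol\V$ which separates the points above $0,1,\infty,\l$. Its quotient is a finite tree in the Berkovich line. We may assume that the Gauss point $y$ of radius $R$ is a vertex. On the cover the monodromy is pro-$p$, hence tame, and Abhyankar's lemma gives the following.
\begin{itemize}
\item For a vertex $w$, the logarithm $\N_w$ of the action of the inertia group of the valuation $w$ is an endomorphism of $\V$ near $w$. If $\l$ specializes to $w$, then $\N_v(\rho_{\theta,\l})=\N_w$.
\item On the annulus of an edge $e$, the monodromy is the product of a representation with finite image and a commuting representation $\exp(t_p\N_e)$. Here $t_p$ is the $\Z_p$-valued Kummer character and $\N_e$ is nilpotent.
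\item If $e$ joins $w$ to $w'$, then $\N_{w'}-\N_w$ is a non-zero multiple of $\N_e$.
\end{itemize}
A Frobenius element $\Phi$ multiplies all these operators, and also $\N_0=\log T_0$, by the order $q$ of the residue field. On $|x|<R$, the projective monodromy of $\V$ is pro-$p$, hence is generated by $T_0$. So $\N_0$ is an endomorphism of $\V$ on this disc.

\emph{Claim: $\N_0$ does not commute with the monodromy at $y$.} Otherwise the projective monodromy group at $y$ is abelian and pro-$p$. The corresponding finite Galois covers are then generically \'etale over the special fiber of the smooth model defined by $y$. By purity of the branch locus and Abhyankar's lemma, this group is the whole projective monodromy group on $|x|\le R$ if $R<1$, and on $\P^1$ if $R=1$. In the first case, the group of $\ol\V$ is a $p$-group on a slightly larger disc, contrary to the choice of $R$. The second case contradicts irreducibility.

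Now $\N_y$ commutes with $\N_0$, so it is a polynomial in $\N_0$. The action of $\Phi$ shows that it is a multiple of $\N_0$. By the claim, $\N_y=0$. If $|\l|<R$, summing along the path from $y$ shows that $\N_v(\rho_{\theta,\l})$ is a non-zero multiple of $\N_0$. This proves (1).

For (2), it suffices to show that $\N_e=0$ for each edge $e$ between $y$ and $\l$. Write $\P^1=X_1\cup X_2$, where $X_1\ni0,y$ and $X_2$ are open discs meeting in the annulus of $e$. Let $\End(X)$ be the algebra of endomorphisms of $\V$ on $X\cap L$. We have
\begin{equation}\label{mv}
\End(e)=\End(X_1)+\End(X_2).
\end{equation}
Indeed, for $f\in\End(e)$, glue the constant first order deformations of $\V$ on $X_1$ and $X_2$ by $1+\epsilon f$. The result is algebraic \cite{lutke} and is trivial near the punctures. By rigidity it is trivial, which gives \eqref{mv}.

The algebra $\End(X_1)$ is a $\Phi$-stable subalgebra of $\ol\Q_p[\N_0]$. So it is spanned by powers of $\N_0$, and by the claim $\N_0$ itself does not occur. By \eqref{mv}, the generalized eigenspaces of $\Phi$ on $\End(e)$ for the eigenvalues $1$ and $q$ lie in $\End(X_2)$. In particular $\N_e\in\End(X_2)$.

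Suppose that $\N_e$ has a block of size $m\ge2$. The indecomposable summands of $\V|_e$ with blocks of size $m$ define a $\Phi$-invariant central idempotent of $\End(e)$ modulo its radical. Lift it to an idempotent in the generalized $1$-eigenspace. Its image is a local system on $X_2\cap L$ which is free over $\ol\Q_p[\N_e]/(\N_e^m)$. Take its determinant over this ring, modulo $\N_e^2$. We obtain an additive $\ol\Q_p$-valued character of the fundamental group of $X_2\cap L$, which restricts on the annulus to a non-zero multiple of $t_p$. It is unramified at the punctures, because $0\notin X_2$ and $T_1$, $T_\infty$ have finite order. But a disc has no non-trivial $p$-power abelian covers, a contradiction.
\end{proof}

\subsection{An auxiliary prime}
The next result is an analogue of the good dihedral primes of \cite{kw,mpv}. The computation follows that of Coleman--McCallum \cite{cm} for Fermat curves.

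\begin{ppn}\label{wild}
Let $\theta$ be of type H with $\theta^M=1$, let $p\mid M$, and let $\l\in L(k)$. For every sufficiently large prime $\ell$ which splits completely in $k(\mu_M)$, there is a generic $\delta\in\Theta$ of some order $\ell^m$ such that $\ol\rho_{\theta\delta,\l}$ is irreducible over $k(\mu_{M\ell^m})$.
\end{ppn}
\begin{proof}
Let $\delta=(\zeta_{\ell^m}^{e_i})$. Up to a twist, the representation is the cohomology $H_c^{n-1}$ of $Y=\{\prod y_i=\l,\ y_i\ne1\}$, with coefficients in a tame Kummer sheaf times the $\ell^m$th Kummer sheaf of $f=\prod(1-y_i)^{e_i}$. The critical scheme of $f$ is given by
\[y_i=\frac{s}{s+e_i},\qquad s^n-\l\prod(s+e_i)=0 .\]
The last polynomial has geometric Galois group $S_n$ over the field of rational functions in the $e_i$. Indeed, it expresses $e_1$ as a rational function of $s$ of degree $n$, and putting $e_2=\dots=e_{r+1}$ produces an $r$-cycle for each $r<n$. By Chebotarev's theorem over finite fields, for large $\ell$ we can choose $(e_i)$ modulo $\ell$, generic, with the polynomial irreducible over $\F_\ell$. Then $f$ has $n$ critical points $P$, conjugate over $\Q_\ell$, which are distinct and non-degenerate modulo $\ell$.

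The value $\log f(P)$ is an analytic function of $(e_i)$ on this residue polydisc, with partial derivatives $\log(1-y_i(P))$. Suppose that it is the same for two roots $s\ne s'$. Then each $(s+e_i)/(s'+e_i)$ is a constant different from $1$. So the $n\ge3$ independent variables $e_i$ are linear combinations of $s$ and $s'$, which is absurd. Hence we can choose integers $e_i$ such that no ratio $f(P)/f(P')$ is a root of unity. For large $m$, the $\ell^m$th Kummer characters of the $f(P)$ are then distinct on the wild inertia group of $K=\Q_\ell(\mu_{\ell^m})$.

Take $\varpi$ in a tame extension of $K$ such that $\varpi^2$ has valuation $m+1/(\ell-1)$. On the ball of radius $|\varpi|$ around $P$, we have $f/f(P)=1+\varpi^2(Q+O(\varpi))$ with $Q$ a non-degenerate quadratic form. So the Kummer sheaf of $f/f(P)$ reduces to the Artin--Schreier sheaf of $Q$ on affine space. For the latter, $H_c^{n-1}\to H^{n-1}$ is an isomorphism of lines. This map factors through the cohomology of $Y$ (cf. \cite[\S2]{mieda}). The balls are disjoint, so we get $n$ independent lines, which span the representation. The group $G_K$ permutes them transitively, and wild inertia acts on them by the Kummer characters of the $f(P)$. These have $\ell$-power order and stay distinct modulo $p$. So the reduction is irreducible on $G_K$.
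\end{proof}

\subsection{Potential diagonalizability}\label{s3.3}
Here $K/\Q_p$ is finite and $n$ is arbitrary. Consider continuous homomorphisms $G_{K'}\to\GL_n(A)$, where $K'/K$ is finite, $A$ is an affinoid domain, and all specializations are crystalline with the same weights. Let $\approx$ be the equivalence relation generated by being two specializations of such a family. It respects isomorphisms, direct sums and tensor products. Characters with the same weights are equivalent.

On an open subgroup, such a family is residually trivial, and so it maps to one component of the crystalline lifting ring of the trivial representation. That ring has regular generic fiber \cite{kisin8}. Hence equivalent representations lie on a common component after a finite extension of $K$.

\begin{thm}\label{pd}
Every potentially crystalline $\rho\colon G_K\to\GL_n(\ol\Q_p)$ is equivalent to a sum of characters. In particular it is potentially diagonalizable.
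\end{thm}

We connect $\rho$ to a diagonal object through Kisin modules which need not be crystalline, following the method of \cite{kisin9}. We then restore the crystalline condition by approximation. We use Fontaine's rings $B_{\max}$, $B_e=B_{\max}^{\vp=1}$ and $B_\dR^+$, and the period $t$. Completed tensor products with an affinoid algebra are taken on Banach subquotients, before passing to limits.

\begin{lem}\label{pert}
Let $A$ be an affinoid algebra and put $B^+=B_\dR^+\widehat\ot A$. Let $\Omega=\beta Dg$, where $\beta,g\in\GL_n(B^+)$ and both $D$ and $t^hD^{-1}$ lie in $M_n(B^+)$. If $g'\in\GL_n(B^+)$ is close enough to $g$ modulo $t^{2h+1}$, then $\gamma\Omega=\beta'Dg'$ for some $\gamma\in\GL_n(B_e\widehat\ot A)$ and $\beta'\in\GL_n(B^+)$.
\end{lem}
\begin{proof}
Put $z=\beta Dg'g^{-1}D^{-1}\beta^{-1}$. Then $z^{\pm1}\in t^{-h}M_n(B^+)$, and $z$ is close to $1$ modulo $t^{h+1}$. Consider the map of Banach spaces
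\[M_n\bigl((B_e\cap t^{-h}B_\dR^+)\widehat\ot A\bigr)\oplus M_n(B^+/t^{2h+1})\to M_n(t^{-h}B^+/t^{h+1}B^+)\]
given by $(\gamma,\beta'')\mapsto\gamma-\beta''z$. For $z=1$ it is a split surjection, by the fundamental exact sequence, and it kills $(1,1)$. So for $z$ near $1$ it kills an element $(\gamma,\beta'')$ near $(1,1)$. Since $t^{h+1}M_n(B^+)\subset tM_n(B^+)z$, we can adjust $\beta''$ so that $\gamma=\beta''z$ exactly, with $\beta''$ invertible. Then $\det\gamma$ is a unit of $B^+$ lying in $B_e\widehat\ot A$, so it lies in $A^\times$. Take $\beta'=\beta''\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pd}]
Twist and enlarge $K$. We may assume that $\rho$ is crystalline, with values in $\GL_n(\cO)$ and trivial reduction. Here $\cO$ is the integer ring of a large $p$-adic field, enlarged as needed, with uniformizer $\varpi$. We may also assume that the weights $\mu_\tau$ at the embeddings $\tau$ of $K$ lie in $[0,h]$.

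Let $W$ be the Witt ring of the residue field of $K$, and let $\pi$ be a uniformizer with minimal polynomial $P(u)$ over $W$. For a $p$-adically complete $\cO$-algebra $R$, put
\[\fS_R=(W\ot R)[[u]]=\prod_{\sigma\colon W\to\cO}R[[u]],\]
with the $R$-linear Frobenius $\vp$ such that $\vp(u)=u^p$. Let $\xi_\tau$ be $u-\tau(\pi)$ in the factor $\tau|_W$, and $1$ in the other factors.

Let $C\in M_n(\fS_\cO)$ be the Frobenius matrix of the Kisin module of $\rho$ \cite{kisin6}. It has \emph{type $\mu$}: the matrix $P^hC^{-1}$ is integral, and the elementary divisors of $C$ at $\xi_\tau=0$ are given by $\mu_\tau$. It is also \emph{residually trivial}: modulo $\varpi$ we have $\ol C=\ol g^{-1}\vp(\ol g)$, for a matrix $\ol g$ which is invertible after inverting $u$.

\emph{Step 1: joining $C$ to a diagonal matrix.} Let $a_{\tau,1},a_{\tau,2},\dots$ be the partition conjugate to $\mu_\tau$, and order all the pairs $(\tau,i)$. Let $\mathcal G$ be the scheme of descending chains of lattices, starting at $\fS_R^n$, whose successive quotients are locally free of rank $a_{\tau,i}$ over $\fS_R/\xi_\tau=R$. It is an iterated Grassmann bundle, so it is smooth and projective over $\cO$. A \emph{flagged matrix} is a chain together with a basis of its last lattice. This functor is formally smooth. In the generic fiber, the chains ending in a lattice of type $\mu$ form a dense open set. So every flagged matrix over the residue field lifts to one of type $\mu$. By properness, every matrix of type $\mu$ over $\cO$ can be flagged.

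By the Iwasawa decomposition, we can choose the basis so that $\ol g$ is upper triangular with powers of $u$ on the diagonal. Let $\ol g_s$ have entries $s^{j-i}\ol g_{ij}$, and put $\ol C_s=\ol g_s^{-1}\vp(\ol g_s)$. For $s\ne0$, this is conjugate to $\ol C$ by a constant matrix. By properness, the diagonal matrix $\ol C_0=(u^{\nu_\sigma})_\sigma$ can also be flagged. So $\nu_\sigma$ lies in the convex hull of the permutations of $\mu_\sigma=\sum_{\tau|\sigma}\mu_\tau$. For a suitable $m$, each $m\nu_\sigma$ is then a sum of $m$ such permutations. Replace $K$ by $K(\pi^{1/m})$ and $C(u)$ by $C(u^m)$. Now $\ol C_0$ lifts to a diagonal matrix
\[C'=\prod_\tau\xi_\tau^{w_\tau\mu_\tau}\qquad(w_\tau\in S_n)\]
of type $\mu$.

Let $Z$ be the variety of pairs consisting of $s$ and a flagging of $\ol C_s$. It is proper and surjective over the $s$-line. Its fibers are fibers of convolution morphisms, which are birational onto normal Schubert varieties, so they are connected (cf. \cite{dhl}). Hence $Z$ is connected. So the reductions of $C$ and $C'$ are joined by a chain of smooth affine curves mapping to $Z$.

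Lift each junction point to a flagged matrix of type $\mu$, using $C$ and $C'$ at the two ends. Lift each curve to a smooth formal curve $\operatorname{Spf}R$ with two disjoint sections. By formal smoothness, there is a residually trivial flagged matrix over $R$ with the prescribed values on the two sections.

\emph{Step 2: periods.} Denote such a matrix again by $C$, and put $A=R[1/p]$. Send $u$ to $[\pi^\flat]\in A_{\inf}$. We solve
\[\vp(X)=XC,\qquad X\equiv\ol g\pmod\varpi,\]
over the $(p,u)$-adic completion of $A_{\inf}\ot R$, by successive approximation. At each step we must solve $\vp(X')-X'\ol C=Z'$ modulo $\varpi$, with $Z'$ integral. Putting $X'=X''\ol g$ turns this into an Artin--Schreier equation, which is solvable over $\C_p^\flat\widehat\ot R/\varpi$. The solution is integral, because $\|\vp(X')\|=\|X'\|^p$. The same remark shows that $\ol g$ is integral.

Choose $\mathfrak t\in A_{\inf}$, non-zero modulo $p$, with $\vp(\mathfrak t)=P\mathfrak t$. The same argument gives $X^*\equiv\mathfrak t^h\ol g^{-1}$ with $\vp(X^*)=P^hC^{-1}X^*$. Then $\mathfrak t^{-h}XX^*$ is fixed by $\vp$ and congruent to $1$. So $X$ is invertible once $\mathfrak t$ is inverted.

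By Dwork's argument \cite[\S2]{kisin8}, there is a unique $Y\equiv1\pmod u$ with $C\vp(Y)=YC(0)$. Both $Y$ and $\mathfrak l^hY^{-1}$ converge on the open unit disc, where $\mathfrak l=\prod_{i\ge0}\vp^i(P/P(0))$. The product $\mathfrak l\mathfrak t$ equals $t$ up to a non-zero constant, and both $\mathfrak t$ and $\vp(\mathfrak l)$ are units of $B_\dR^+$. Hence
\[\Omega=XY\in\GL_n(B_{\max}\widehat\ot A),\qquad\vp(\Omega)=\Omega\,C(0),\]
and $X$ and $\vp(Y)$ are invertible over $B_\dR^+\widehat\ot A$.

Put $\xi=u-\pi$. Away from finitely many points, $C$ has type $\mu$, and hence so has $Y$ at $\xi=0$. So on a connected affinoid subdomain containing the two marked points, whose ring we again call $A$, we can write
\[Y=\beta_0\,\xi^\mu g,\qquad \beta_0,g\in\GL_n\bigl((K\ot A)[[\xi]]\bigr).\]
Here $\xi^\mu$ is $\xi^{\mu_\tau}$ in the factor $\tau$. The possible $g$ form a Zariski locally trivial torsor under the unit group of an algebra, so we may prescribe $g$ at the two marked points. Choose these values so that they agree at the junctions. At the two ends of the chain, choose them independent of $\xi$. At the diagonal end we can take $g=1$. At the first end, Kisin's construction \cite[\S1.2]{kisin6} provides a constant $g$, which describes the Hodge filtration of $\rho$. We now have $\Omega=\beta t^\mu g$ with $\beta\in\GL_n(B_\dR^+\widehat\ot A)$.

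\emph{Step 3: approximation.} By Colmez \cite{colmez}, $\ol K$ is dense in $B_\dR^+$. Choose $\xi'\in\ol K$ very close to $\xi$ modulo $t^{2h+1}$, the same for all curves of the chain, and put $K'=K(\xi')$. Truncate $g$ modulo $\xi^{2h+1}$ and substitute $\xi'$ for $\xi$. This gives $g'\in\GL_n(K'\ot A)$ close to $g$. By Lemma \ref{pert}, there is a matrix $\Omega'=\gamma\Omega=\beta't^\mu g'$, and it still satisfies $\vp(\Omega')=\Omega'C(0)$. For $\sigma\in G_{K'}$, put
\[\rho_A(\sigma)=\Omega'\sigma(\Omega')^{-1}=\beta'\,\e(\sigma)^{-\mu}\,\sigma(\beta')^{-1}.\]
This matrix is fixed by $\vp$ and invertible over $B_\dR^+\widehat\ot A$, so it lies in $\GL_n(A)$. Thus $\rho_A$ is a homomorphism, and reduction modulo $t$ shows that it is continuous.

At each point, the columns of $\Omega'$ form a basis of $D_{\mathrm{cris}}$. So the specialization is crystalline of weights $\mu$, with Frobenius $C(0)$ and filtration determined by $g'$. These data agree at the junctions. At the two ends we have $g'=g$. Hence the chain starts at $\rho|_{G_{K'}}$ and ends at a sum of characters.
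\end{proof}

\section{Automorphy lifting}\label{s4}

\subsection{Known results}
A finite subgroup $G\subset\GL_m(\ol\F_p)$ is \emph{adequate} if its semisimple elements span the matrix algebra and $H^1(G,\ol\F_p)=H^1(G,\ad/\ol\F_p)=0$.

\begin{thm}[{\cite[Theorem 5.1]{thorne}}]\label{tho}
Let $p$ be any prime and $\rho$ a regular polarized representation of $G_F$ with $\ol\rho(G_{F(\mu_p)})$ adequate. If $p=2$ and $\dim\rho$ is even, suppose that the reduced pairing is not alternating for some $c$ (strong residual oddness). Let $r$ be polarized and automorphic with $\ol r\simeq\ol\rho$. Suppose that at each finite place $v$, the representations $r$ and $\rho$ lie on a common component of the local lifting ring, taken potentially crystalline if $v\mid p$. Then $\rho$ is automorphic.
\end{thm}

\begin{thm}[{\cite[Theorems 4.2.1, 4.3.1]{blggt}}]\label{blg}
Let $p\ge2n+2$ and $\mu_p\not\subset F$. Let $\rho$ be regular, polarized and potentially diagonalizable above $p$, with $\ol\rho$ irreducible on $G_{F(\mu_p)}$.
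\begin{enumerate}
\item If $\ol\rho$ has a polarized automorphic lift which is potentially diagonalizable above $p$, then $\rho$ is automorphic.
\item Suppose that $F/F^+$ is unramified at all finite places and split above $p$, and that $\ol\rho$ is unramified outside $p$. Then $\ol\rho$ has a regular polarized lift which is unramified outside $p$ and potentially diagonalizable above $p$.
\end{enumerate}
\end{thm}

\begin{thm}\label{pot}
Suppose that one member of the compatible system $\rho_{\theta,\l}$ is irreducible. Then the system becomes automorphic over a finite CM extension \cite[Theorem 2.1]{pt}. Consequently the Jordan type of $\N_v$ is the same for all members, including those with $v\mid p$. Moreover $\ol\rho_{\theta,\l}$ is irreducible on $G_{F(\mu_p)}$ for a set of primes $p$ of density one, by \cite{xia} and \cite[Proposition 5.3.2]{blggt}.
\end{thm}

\subsection{A lifting theorem at every prime}

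\begin{thm}\label{lift}
Let $F\supset\mu_{2p}$, and let $\rho$ be regular and polarized of dimension $n\in\{3,4,5\}$. Assume the following.
\begin{itemize}
\item[(a)] Either $p\ge2n+2$ and $\ol\rho$ is irreducible, or the projective image of $\ol\rho$ lies between $\PSL_n(q)$ and $\PGL_n(q)$ for a power $q>9$ of $p$. If $p=2$ and $n=4$, the reduced pairings are not alternating.
\item[(b)] $\ol\rho\simeq\ol r$ for a polarized automorphic $r$.
\item[(c)] Each $\N_v(\rho)$ is zero or regular. If it is regular and $v\nmid p$, then $\N_v(r)$ is regular.
\item[(d)] If $\N_v(\rho)\ne0$ for some $v\mid p$, then $\rho$ has consecutive weights and becomes automorphic over a finite CM extension.
\end{itemize}
Then $\rho$ is automorphic.
\end{thm}
\begin{proof}
In Steps 1 and 2 we suppose that $\N_v(\rho)=0$ for all $v\mid p$. Let $\Sigma'$ be the set of places where $\N_v(\rho)\ne0$.

\emph{Step 1: changing $r$.} We construct a polarized automorphic lift $r_1$ of $\ol\rho$, with weights as far apart as we please, such that $\N_v(r_1)$ is regular for $v\in\Sigma'$ and zero elsewhere.

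After a base change, the places above $p$ and the ramified places split over $F^+$. At the ramified places $v\nmid p$, we may assume that $r$ is unipotently ramified and $q_v\equiv1\pmod{p^n}$. We may also assume that $r$ comes from the definite unitary group which is attached to a division algebra at $\Sigma'$ and is quasi-split at the other finite places (\cite[\S3.3]{cht}, \cite{lab}). Choose a level $U$ and a character $\chi$ of $U$ as follows.
\begin{itemize}
\item At $\Sigma'$, take the maximal compact subgroup, with $\chi$ trivial.
\item At the other ramified places $v\nmid p$, take the Iwahori subgroup, with $\chi$ given by $n$ distinct characters of $p$-power order. This is the device of Skinner--Wiles.
\item At $v\mid p$, take a deep subgroup $1+\varpi_v^iM_n(\cO_v)$, with $\chi(1+\varpi_v^iX)=\psi_0(\operatorname{tr}\beta\ol X)$. Here $\psi_0$ is a non-trivial additive character of the residue field, and $\beta$ has irreducible characteristic polynomial over that field. Every irreducible representation containing $\chi$ is supercuspidal \cite{carayol}.
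\end{itemize}
This level is neat, so the space of forms is an exact functor of the coefficient module. For every weight, the reduction of the coefficient module twisted by $\chi$ has only trivial constituents. So the maximal ideal of $\ol\rho$ occurs in every weight with character $\chi$. Any resulting eigenform gives $r_1$.

\emph{Step 2: a tensor product.} After a base change, Theorem \ref{pd} gives characters of $G_{F_v}$, for each $v\mid p$, with $\rho\approx\bigoplus_i\chi_{v,i}$ and $r_1\approx\bigoplus_i\chi'_{v,i}$ at $v$. Define a solvable group $\Gamma=A\rtimes H$ by
\[\Gamma=\begin{cases}\Z/n\Z\quad(H=1)&\text{if }p\nmid n,\\ \F_p\rtimes\F_p^\times&\text{if }p=n,\\ \F_8\rtimes\F_8^\times&\text{if }p=2,\ n=4.\end{cases}\]
Then $m=|A|$ is a multiple of $n$. Since $\Gamma$ is a quotient of a wreath product of abelian groups, class field theory gives a totally real $\Gamma$-extension of $F^+$, split above $p$, whose compositum $\widetilde F$ with $F$ is linearly disjoint from $F(\ol\rho)$ over $F$. Let $F_H$ and $F_A$ be the fixed fields of $H$ and $A$.

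Put $Q=\bigoplus_{0\le i<m/n}\e^{-iB}$ with $B$ large. Choose one place $v$ in each conjugate pair above $p$. By \cite[Lemma A.2.5]{blggt}, there are algebraic characters $\psi,\psi'$ of $G_{F_H}$ with $\psi\psi^c=\psi'\psi'^c=\e^{n-nm}$ and with the following weights. At the $m$ places above $v$, the weights of $\psi$ are those of the summands of $Q\ot\bigoplus\chi_{v,i}$, and the weights of $\psi'$ are those of the summands of $Q\ot\bigoplus\chi'_{v,i}$.

After twisting by Teichm\"uller characters, we may assume that $\ol\psi=\ol\psi'=\phi/\phi^c$. Here we take $\phi$ of large prime order, ramified at exactly one place above some prime which splits completely in $\widetilde F$. Then the $m$ conjugates of $\ol\psi$ are distinct on $G_{\widetilde F}$. Put
\[\mathcal R=\rho\ot\Ind_{F_H}^F\psi',\qquad\mathcal R_1=r_1\ot\Ind_{F_H}^F\psi .\]
These are polarized and regular, and they have the same reduction. If $p=2$ and $n=4$, the reduced pairing is the product of a non-alternating form and a diagonal form, so it is not alternating.

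We check adequacy. Consider these conditions on a group $G$: its semisimple elements span the matrix algebra; $H^1(G,\ol\F_p)=H^1(G,\ad)=0$; and $H^2(G,\ol\F_p)=0$ if $p\mid n$. They depend only on the projective image, and they pass to exterior tensor products by the K\"unneth formula. They imply that the tensor product is adequate, since $p\mid nm$ only if $p\mid n$.

They hold for $\ol\rho$, by \cite[Theorem 1.1 and the section on $\mathrm{SL}_n(q)$]{ght} and because the Schur multiplier of $\PSL_n(q)$ has order prime to $p$. They hold for $\Ind\ol\psi$ if $p\nmid n$, since its image has order prime to $p$. If $p\mid n$, they hold for the following reasons.
\begin{itemize}
\item Any point of $A$ is moved to any other by an element of $\Gamma$ of order prime to $p$. This gives the spanning condition.
\item $H^1(G,\ad)=H^1(\Gamma,\ol\F_p[A])=H^1(H,\ol\F_p)=0$.
\item $H^i(G,\ol\F_p)=H^i(A,\ol\F_p)^H=0$ for $i=1,2$. For $\F_8$, this holds because no power of $2$, and no sum of two powers of $2$, is divisible by $7$. For $\F_p$, the group $H$ acts by a faithful character in both degrees.
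\end{itemize}
Finally, the two projective images are independent. Indeed, a common quotient has order prime to that of $\phi$, so it is a quotient of $\Gamma$, and hence trivial. Thus $\ol{\mathcal R}$ has adequate image.

Over $F_A$, the representation $\mathcal R_1$ is irreducible and is induced from $r_1\ot\psi$ along the abelian extension $\widetilde F/F_A$. By automorphic induction and descent, $\mathcal R_1$ is automorphic. At the chosen places $v\mid p$, both $\mathcal R$ and $\mathcal R_1$ are equivalent to $Q\ot\bigoplus\chi_{v,i}\ot\bigoplus\chi'_{v,i}$; the conjugate places follow by duality. At $v\nmid p$, after a base change, $\psi$ and $\psi'$ are unramified, while $\rho$ and $r_1$ are both unramified or are both unramified twists of the special representation. Varying the Frobenius, the twist and the basis puts $\mathcal R$ and $\mathcal R_1$ in one family over an affinoid domain.

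So, after a further base change, Theorem \ref{tho} applies, and $\mathcal R$ is automorphic. By \cite[Lemma 2.2.4]{blggt}, which undoes solvable induction, $\rho\ot\psi'$ is automorphic over $\widetilde F$. Hence $\rho$ is automorphic.

\emph{Step 3: monodromy above $p$.} After a base change, $\rho$ is semistable everywhere, and the ramified places and the places above $p$ split over $F^+$. Let $\Sigma$ contain one place from each conjugate pair of places $v\mid p$ with $\N_v(\rho)\ne0$, and suppose that $\Sigma\ne\emptyset$. At $v\in\Sigma$ the slopes and the weights are consecutive, so $\rho$ is ordinary.

The identity component of the Zariski closure of the image of $\rho$ is reductive, and its Lie algebra contains a regular nilpotent element. So its derived group contains a principal $\mathrm{SL}_2$. It follows that the image of $G_{F'(\mu_{p^\infty})}$ is enormous in the sense of Newton--Thorne, for every finite $F'/F$. Their theorem \cite[Theorem A]{nt} states that the adjoint Selmer group of a polarized automorphic representation with this property vanishes. By (d) and restriction, $H^1_f(F^+,\ad\rho)=0$. By purity, $H^1_g(F^+,\ad\rho)=0$.

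Let $\mathcal X$ be the rigid space of polarized lifts of $\ol\rho$ which are unramified at the places prime to $p$ where $\rho$ is, are crystalline with the weights of $\rho$ at the places above $p$ outside $\Sigma\cup\Sigma^c$, and carry an invariant flag at each $v\in\Sigma$. The inertial characters on the flags define a map from $\mathcal X$ to the character space $\mathcal W$ of $\prod_{v\in\Sigma}(\cO_v^\times)^n$.

The Euler characteristic formula, in characteristic zero at $\rho$, gives $\dim_\rho\mathcal X\ge\dim\mathcal W$. Indeed, the local conditions above $p$ contribute $\dim\mathcal W+[F^+:\Q]\,n(n-1)/2$, and the real places contribute $-[F^+:\Q]\,n(n-1)/2$. A tangent vector to the fiber of $\mathcal X\to\mathcal W$ is an ordinary deformation with fixed inertial characters. It is therefore semistable at $\Sigma$, and it lies in $H^1_g=0$. Hence $\mathcal X\to\mathcal W$ is a local isomorphism at $\rho$.

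We obtain lifts $\rho_i\to\rho$ whose weights at $\Sigma$ are algebraic, have gaps at least $2$, and tend $p$-adically to those of $\rho$. They are crystalline above $p$. At $v\nmid p$, the pure representation $\rho$ is a smooth point of its lifting ring, so for large $i$ the $\rho_i$ have the same restriction to inertia as $\rho$. By Steps 1 and 2, they are automorphic.

They therefore come from forms of one fixed level $U$ on a definite unitary group, and these forms are ordinary at $\Sigma$. Let $\mu_i$ and $\mu$ be the weights of $\rho_i$ and $\rho$. For each $\nu$ and all large $i$, Hida theory gives a Hecke equivariant isomorphism
\[S_{\mu_i}(U,\cO/p^\nu)^{\mathrm{ord}}\simeq S_\mu(U,\cO/p^\nu)^{\mathrm{ord}} .\]
See \cite[\S2]{ger}; the proof there works one place at a time, and we apply it at $\Sigma$. So a Hecke operator which kills $S_\mu(U,\cO)$ has eigenvalues at $\rho_i$ tending to $0$, and hence vanishes at $\rho$. Thus the eigensystem of $\rho$ occurs in $S_\mu(U,\ol\Q_p)$, and $\rho$ is automorphic.
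\end{proof}

\section{The main theorem}\label{s5}

\begin{ppn}\label{step}
Let $\theta,\theta'$ be congruent modulo $p$ as in Lemma \ref{cong}, and let $F\supset\mu_{2p}$. Suppose that $T_1$ and $T_\infty$ have finite order on $\V_{\theta'}$, and that $\ol\rho_{\theta',\l}$ satisfies condition (a) of Theorem \ref{lift}. If $\rho_{\theta,\l}$ is automorphic, then so is $\rho_{\theta',\l}$.
\end{ppn}
\begin{proof}
We apply Theorem \ref{lift}. Lemma \ref{cong} gives (b). Proposition \ref{gal} and Theorem \ref{pot} give (d). For $v\nmid p$, Proposition \ref{dich} gives (c), since the radius $R$ is the same for $\theta$ and $\theta'$. For $v\mid p$, apply Proposition \ref{dich} to a member of the compatible system at another large prime, and use Theorem \ref{pot}.
\end{proof}

We write $\theta\xrightarrow{p}\theta'$ for an application of this proposition.

\begin{thm}\label{main}
Let $k$ be a totally real number field, $d\in\{2,3,4\}$, $N\ge3$, and let $a_0,\dots,a_d\in N^{-1}\Z/\Z$ be non-zero. For all but finitely many $\l\in L(k)$, there is a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_{d+1}$ over $k(\mu_N)$ such that, for every $p$, the semisimplification of $V_{a,\l}$ is the Galois representation attached to $\Pi$.
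\end{thm}
\begin{proof}
Let $\theta_a$ be the corresponding parameter of type H. Let $M$ be a multiple of $4N$ which kills $\theta_E$, $\theta_W$ and $\theta_W'$. Choose a prime $\ell\equiv-1\pmod{8M}$ so large that (A) applies with $p=\ell$ to $\theta_E$, $\theta_W$, $\theta_W'$ and $\theta_a$, and that (B) applies with $q>9$. Choose generic parameters $\delta_S$ and $\delta_H$ of order $\ell$, of types S and H. Put $F=k(\mu_{M\ell})$.

Consider the chains
\begin{gather*}
\theta_E\xrightarrow{\ell}\theta_E\delta_S\to\cdots\to\theta_W\delta_S\xrightarrow{\ell}\theta_W\qquad\text{at the argument }z(\l),\\
\theta_W'\xrightarrow{\ell}\theta_W'\delta_H\to\cdots\to\theta_a\delta_H\qquad\text{at the argument }\l .
\end{gather*}
The unlabeled arrows change the $p$-primary component of the parameter, for one prime $p\mid M$ at a time. The target of every arrow is generic, so $T_1$ and $T_\infty$ have finite order on it.

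Only finitely many residual sheaves occur. By Proposition \ref{spec}, after we discard finitely many $\l$, condition (a) holds at every arrow, and $\ol\rho_{\theta_a,\l}$ is irreducible modulo $\ell$ on $G_F$. Only finitely many $j$-invariants in $k$ belong to non-modular elliptic curves \cite[Theorem 5]{fls}. So we may also assume that $E_{z(\l)}$ is modular.

By the symmetric square, cube and fourth power liftings \cite{gj,ks,kim}, the representation $\rho_{\theta_E,z(\l)}$ is automorphic over $F$. The first chain shows that $\rho_{\theta_W,z(\l)}$ is automorphic. By Lemma \ref{quad}, so is $\rho_{\theta_W',\l}$. The second chain shows that $\rho_{\theta_a\delta_H,\l}$ is automorphic.

It remains to remove $\delta_H$. The local monodromies of $\cH_{\theta_a}$ at $1$ and $\infty$ may have infinite order, so Proposition \ref{step} need not apply. We use a second prime, depending on $\l$. By Theorem \ref{pot}, we can choose a large prime $\ell'$, split completely in $F$, with two properties. The $\ell'$-adic representation $\rho=\rho_{\theta_a,\l}$ is crystalline above $\ell'$. The reductions modulo $\ell'$ of $\rho$ and of $\rho_{\theta_a\delta_H,\l}$ are irreducible on $G_{F(\mu_{\ell'})}$.

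Proposition \ref{wild}, applied with $M\ell$ and $p=\ell$, gives a generic $\delta'$ of order $\ell'^m$ such that $\rho_{\theta_a\delta',\l}$ is irreducible modulo $\ell$ over $F'=F(\mu_{\ell'^m})$. The two reductions modulo $\ell'$ stay irreducible over $F'$, since $\ell'>n$. Over $F'$ we therefore have the chain
\[\theta_a\delta_H\xrightarrow{\ell'}\theta_a\delta_H\delta'\xrightarrow{\ell}\theta_a\delta' .\]
By Lemma \ref{cong}, $\ol\rho$ has a polarized automorphic lift over $F'$.

By Theorem \ref{pd}, $\rho$ is potentially diagonalizable above $\ell'$. Make a base change of $F$, linearly disjoint from $F'(\ol\rho)$, after which Theorem \ref{blg} (2) applies. It gives a lift $r$ of $\ol\rho$ with $\N_v(r)=0$ for all $v$. By Theorem \ref{lift}, $r$ is automorphic over $F'$, and hence over $F$. By Theorem \ref{blg} (1), $\rho$ is automorphic. It descends to $k(\mu_N)$ because it is irreducible. The statement for all $p$ follows by compatibility.
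\end{proof}

\section{Complements}\label{s6}

\subsection{Calabi--Yau threefolds}
There are fourteen multisets $a$ of four non-zero elements of $\Q/\Z$ which are stable under multiplication by $\widehat\Z^\times$. They give the fourteen hypergeometric families of \cite{dm}.

\begin{cor}\label{cy}
Let $X$ be a smooth projective family of threefolds over a dense open subset of $L_k$. Let $W\subset H^3(X)$ be a summand of rank four, defined over $k$, whose geometric monodromy is one of these fourteen systems. Then for all but finitely many $\l\in k$, the representation $W_\l$ of $G_k$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_4$ over $k$. In particular, $L(W_\l,s)$ is entire and satisfies the expected functional equation. This applies to $H^3$ of the mirror quintic.
\end{cor}
\begin{proof}
Over $k(\mu_N)$, the representation $W_\l$ is a twist of $\rho_{\theta_a,\l}$ by an algebraic Hecke character. For all but finitely many $\l$, it is therefore automorphic there, and irreducible for $p=\ell$. Poincar\'e duality makes $W_\l$ symplectic with multiplier $\e^{-3}$ (for the mirror quintic, and in general by the self-duality of $\cH_{\theta_a}$, up to a twist of finite order). Now descend to $k$ by \cite[Lemma 2.2.2]{blggt} and \cite[Lemma 1.5]{blght}. The assertion on the $L$-function follows from local-global compatibility.
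\end{proof}

For $k=\Q$, the only modularity theorem needed at the start of the chain is that for elliptic curves over $\Q$.

\subsection{What remains open}
We expect Theorem \ref{main} to hold for every $d$ and every $\l$, with $\Pi$ isobaric when $V_{a,\l}$ is reducible. Our proof falls short of this in two ways.

First, the exceptional set comes from Faltings' theorem, so we cannot list it. It always contains $\l=-1$, where $z(\l)=1$ is a singular point of the second family.

Secondly, the bound $d\le4$ enters at the start of the chain. By \eqref{ep}, the system $\Sym^{n-1}H^1(E)$ is not rigid for $n\ge6$, so it no longer belongs to Simpson's families. A proof in higher rank along these lines needs another automorphic member of one of the two families.

\end{document}
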